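\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{conj}[theor]{Conjecture}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\oQ}{\overline{\QQ}}
\newcommand{\oS}{\overline S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{On the size of the fields of definition of isolated Hodge loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
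An isolated point of the Hodge locus of a family of varieties over a number field is expected to be algebraic, with a field of definition whose degree is at least a fixed power of the complexity of the point.

We prove this lower bound, with effective constants, for the points where the fibres of two families of elliptic curves over a rational curve become isogenous. The base may have any genus, provided that the difference of the two Hodge bundles is torsion whenever it has degree zero. The bound was known when this degree is non-zero. The proof attaches to an isogeny an algebraic number of logarithmic height, which approximates a period when the point is near a cusp.

We deduce the Zilber--Pink conjecture for every Hodge generic rational curve in $Y(1)^n$ over $\oQ$, for every $n$, with no hypothesis of asymmetry or of degeneration.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Isolated Hodge loci}

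\subsubsection{The general setting}
Let $\VV$ be the variation of Hodge structure of a smooth projective family over a base $S$, both defined over a number field. The locus where the fibres of $\VV$ acquire extra Hodge tensors is a countable union of algebraic subvarieties \cite{CDK}, the special subvarieties. Klingler, Otwinowska and Urbanik \cite{KOU} proved that the weakly non-factor ones are defined over $\oQ$. Their argument rests on monodromy, so it does not reach special points.

There are two questions to ask about the field of definition of a special point: is it a number field, and how large is it? We do not settle the first question in general. This paper concerns the second, which is the arithmetic part of the Zilber--Pink conjecture (see \cite{HP16}, and \cite{BKU} for general variations). We study it for products of elliptic curves, where the first question has an elementary answer.

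\subsubsection{Pairs of elliptic curves}\label{setting}
Let $\oS$ be a smooth projective geometrically connected curve over a number field $K\subset\CC$. Let $j_1,j_2\in K(\oS)$ be two functions, not both constant, let $D_1,D_2$ be their polar divisors, and let $S$ be the complement of their poles. Write $\Phi_N$ for the modular polynomial of level $N$. We assume throughout that no $\Phi_N(j_1,j_2)$ vanishes identically.

Over an open subset of $S$ choose families of elliptic curves $E_1,E_2$ with invariants $j_1,j_2$, and put $\VV=\operatorname{Hom}(H_1(E_1),H_1(E_2))$. A non-zero integral Hodge class in a fibre of $\VV$ is an isogeny. Accordingly we call $s\in S(\CC)$ an \emph{isogeny point} if $\Phi_N(j_1(s),j_2(s))=0$ for some $N$. Such a point is algebraic. We denote by $N(s)$ the least possible $N$, and put
\[
d(s)=[K(s):\QQ],\qquad h(s)=h(j_1(s))+h(j_2(s)),
\]
where $h$ is the absolute logarithmic Weil height.

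\subsection{The size of their fields of definition}

The expected behaviour is the following case of the large Galois orbits conjecture of Habegger and Pila \cite{HP16}.

\begin{conj}\label{LGO}
There are constants $C,\kappa$ such that $N(s)\le C\,d(s)^\kappa$ for every isogeny point $s$.
\end{conj}

Its main purpose is the Zilber--Pink conjecture for curves in $Y(1)^n=\mathbb A^n$. The special subvarieties of $Y(1)^n$ are the irreducible components of the loci defined by modular relations between coordinates and by setting coordinates equal to singular moduli. A curve is \emph{Hodge generic} if it lies in no strict special subvariety.

\begin{conj}[Zilber--Pink]\label{ZP}
An irreducible Hodge generic curve in $Y(1)^n$ has only finitely many points in the union of the special subvarieties of codimension at least $2$.
\end{conj}

The closest earlier results are the following.

\medskip
(1) For Conjecture \ref{LGO}. If $\deg D_1\ne\deg D_2$, Habegger \cite{Hab} proved that $h(s)\ll\log 3N(s)$, and the conjecture follows from the isogeny estimates of Masser and W\"ustholz \cite{MW}. For all curves, the theorem of Cadoret and Tamagawa \cite{CT} shows that there are finitely many isogeny points of bounded degree when $j_1,j_2$ are non-constant. It relies on Faltings' theorems and gives no rate.

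\medskip
(2) For Conjecture \ref{ZP}, over $\oQ$. Habegger and Pila \cite{HP12} proved it for asymmetric curves, whose non-constant coordinates have distinct degrees apart from at most one pair. Daw and Orr \cite{DO} proved it for curves whose closure contains $(\infty,\dots,\infty)$. A recent preprint of Papas \cite{Pap} treats all curves in $Y(1)^3$, and \cite{OAI} treats the analogous problem in $\mathcal A_2$.

\begin{rem}
The works \cite{DO}, \cite{Pap} and \cite{OAI} bound heights through relations between values of $G$-functions at points lying in an unlikely intersection. Conjecture \ref{LGO} is about all isogeny points, which satisfy only one condition.
\end{rem}

\subsection{Main results}

\begin{defi}
The pair $(j_1,j_2)$ is \emph{of Manin--Drinfeld type} if the class of $D_1-D_2$ in $\operatorname{Pic}(\oS_{\oQ})$ either has non-zero degree or is torsion.
\end{defi}

Every pair on a rational curve is of Manin--Drinfeld type. In arbitrary genus, so is every pair with $D_1=D_2$, and every pair whose poles lie in a torsion packet, such as the set of cusps of a modular curve or of a Fermat curve.

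\begin{theor}\label{main}
There is an absolute constant $\kappa$ with the following property. If $(j_1,j_2)$ is of Manin--Drinfeld type, there is an effectively computable constant $C$ such that every isogeny point $s$ satisfies
\[
N(s)\le C\,d(s)^\kappa\qquad\text{and}\qquad h(s)\le C\,d(s)^\kappa .
\]
\end{theor}

\begin{cor}\label{cor1}
Conjecture \ref{LGO} holds whenever $\oS$ has genus zero. In that case, for every $d$, the isogeny points of degree at most $d$ form a finite set which can be determined effectively.
\end{cor}

\begin{cor}\label{cor2}
Let $Y\subset Y(1)^n$ be an irreducible Hodge generic curve over $\oQ$. Conjecture \ref{ZP} holds for $Y$ in each of the following cases:
\begin{itemize}
\item[(a)] $Y$ is rational;
\item[(b)] more generally, on the smooth projective model of $Y$, at most one unordered pair of non-constant coordinates fails to be of Manin--Drinfeld type.
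\end{itemize}
\end{cor}

Case (b) contains the asymmetric curves. An example outside the results listed in (2) is the curve $t\mapsto\big(\frac1t,\frac1{t-1},\frac1{t-2},\frac1{t-3}\big)$ in $Y(1)^4$.

\section{Hodge classes versus Hodge bundles, multiplier versus period}

In this section we construct the number on which the proof rests, and we reduce Theorem \ref{main} to a height bound.

The middle graded piece of the Hodge filtration of $\VV$ is $\cL\oplus\cL^{-1}$, where $\cL$ is the quotient of the Hodge bundles of $E_1$ and $E_2$. The canonical extension of $\cL$ has class $(D_1-D_2)/12$ in $\operatorname{Pic}(\oS)\otimes\QQ$. An isogeny of degree $N$ at $s$ acts on differentials, and so defines a vector in $\cL_s$, its multiplier. The size of this vector is controlled by $N$ at every place. When $\deg\cL\neq0$, the product formula then bounds $h(s)$; this is Habegger's bound.

When $\cL$ is torsion the product formula says nothing. In exchange the multiplier becomes a \emph{number}, of height $O(\log N)$ however large $h(s)$ may be. Near a cusp this number is close to a period, and transcendence theory limits how close it can be. The way we use linear forms in logarithms near the cusps is modelled on the work of Andr\'e \cite{An}, K\"uhne \cite{Ku} and Bilu--Masser--Zannier \cite{BMZ} on pairs of singular moduli. There the number of small height is a quadratic irrationality.

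\medskip
We first fix some notation. Implied constants are effective, unless stated otherwise, and depend only on $(K,\oS,j_1,j_2)$ and on choices made once for these data. We may replace $K$ by a finite extension.

For a place $v$ of $K$ let $\CC_v$ be the completed algebraic closure of $K_v$, with the absolute value extending the usual one on $\QQ$. Let $K'/K$ be finite and let $\varphi$ be a function of the pairs $(v,\sigma)$, where $\sigma\colon K'\to\CC_v$ is a $K$-embedding. We put
\[
\int\varphi=\frac1{[K':\QQ]}\sum_v[K_v:\QQ_v]\sum_\sigma\varphi(v,\sigma)
\]
and omit $\sigma$ from the notation. Thus $h(\alpha)=\int\log^+|\alpha|$, and each $v$ has total mass at most $1$. The symbol $O_v(1)$ denotes a quantity bounded by a constant which depends only on $v$ and is zero for almost all $v$. We write $\cF$ for the closed standard fundamental domain of $\mathrm{SL}_2(\ZZ)$, and $\Delta(q)=q\prod_{n\ge1}(1-q^n)^{24}$.

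\medskip
Let $s$ satisfy $\Phi_N(j_1(s),j_2(s))=0$ and put $d=d(s)$. From now on $E_1,E_2$ are elliptic curves over $K(s)$ with invariants $j_1(s),j_2(s)$, and $\phi\colon E_1\to E_2$ is a cyclic isogeny of degree $N$. A finite subgroup of $\mathrm{GL}_2(\ZZ)$ has order at most $12$, so $\phi$ is defined over a field $K'$ with $[K':K(s)]\le12$. The ratio of discriminants
\[
\psi=\frac{\Delta(E_1,\phi^*\omega)}{\Delta(E_2,\omega)}\in K'^\times
\]
does not depend on the non-zero invariant differential $\omega$ on $E_2$. At each $(v,\sigma)$ we express it through a local multiplier $w$.

\begin{enumerate}
\item Suppose $v$ is archimedean. Write $E_i(\CC)=\CC/(\ZZ\tau_i+\ZZ)$ with $\tau_i\in\cF$, and put $q_i=\exp(2\pi i\tau_i)$. Then $\phi$ is multiplication by a number $w$. There are integers $a,b,c,e$ with $ae-bc=N$ and
\begin{equation}\label{matrix}
w=c\tau_2+e,\qquad w\tau_1=a\tau_2+b,\qquad N/w=a-c\tau_1 .
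\end{equation}
Non-zero vectors of both lattices have length at least $1$, so $1\le|w|\le N$. Taking real and imaginary parts gives $|c|\le2|w|$ and $|a|,|c|,|e|\le2N$. Moreover $|b|\le5N^2$: use the determinant if $c\ne0$, and the real part of the second equation if $c=0$.

\item Suppose $v$ is finite and $|j_1(s)|>1$. Then $|j_2(s)|>1$, and $E_i(\CC_v)=\CC_v^\times/q_i^\ZZ$ are Tate curves. The isogeny is induced by $X\mapsto X^w$, where $w$ is an integer dividing $N$ and $q_1^w=q_2^{N/w}$.

\item Suppose $v$ is finite and $|j_1(s)|\le1$. Then $|j_2(s)|\le1$, and both curves have good reduction over $\CC_v$. Choose generators $\eta_i$ of the invariant differentials of their smooth models and write $\phi^*\eta_2=w\eta_1$. Both $\phi$ and its dual extend to the models, so $|N|\le|w|\le1$. Here $|\psi|=|w|^{-12}$.
\end{enumerate}

In the first two cases
\begin{equation}\label{psi}
\psi=w^{-12}\,\Delta(q_1)/\Delta(q_2),
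\end{equation}
and $\log|\Delta(q_i)|=-\log^+|j_i(s)|+O_v(1)$. In all three cases, therefore,
\begin{equation}\label{local}
\begin{gathered}
\log|\psi|=\log^+|j_2(s)|-\log^+|j_1(s)|-12\log|w|+O_v(1),\\
\big|\log|w|\big|\le\big|\log|N|\big| .
\end{gathered}
\end{equation}

\begin{lem}\label{small}
\begin{itemize}
\item[(a)] $|h(j_1(s))-h(j_2(s))|\ll\log3N$.
\item[(b)] Suppose that $k(D_1-D_2)$ is the divisor of a function $u\in K(\oS)$, with $k\ge1$. Then the number $\mu=\psi^k/u(s)$ has degree at most $12d$ and height $h(\mu)\ll\log3N$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\int\big|\log|N|\big|=2\log N$. So (a) follows from \eqref{local} and the product formula for $\psi$.

The function $\log^+|j_i|$ is a Weil function for $D_i$, and $-\log|u|$ is one for $k(D_1-D_2)$. Two Weil functions for the same divisor differ by $O_v(1)$. Hence
\[
\log|u|=k\big(\log^+|j_2|-\log^+|j_1|\big)+O_v(1).
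\]
With \eqref{local} this gives $\log|\mu|=-12k\log|w|+O_v(1)$, and (b) follows.
\end{proof}

We use two results from transcendence theory. The first is the isogeny estimate of \cite{MW}, in the form given by \cite[Th.~1.4]{GR}, with the Faltings height bounded by the height of the invariant.

\begin{theor}\label{isog}
Let $E,E'$ be elliptic curves over a number field of degree $d$ which are isogenous over $\oQ$. They are related by a cyclic isogeny of degree at most $C_0\,d^2\big(1+h(j(E))+\log d\big)^2$, where $C_0$ is absolute and effective.
\end{theor}

The second is a weak form of the lower bounds for linear forms in logarithms on commutative algebraic groups \cite{PW}, \cite{HK}.

\begin{theor}\label{forms}
For $1\le i\le n$ let $G_i$ be $\GG_a$, $\GG_m$ or an elliptic curve in Weierstrass form over $\oQ$, and let $u_i\in\CC$ satisfy $\exp_{G_i}(u_i)\in G_i(\oQ)$. There are effective constants $\kappa_n$, depending only on $n$, and $C_1$, depending on the $G_i$ and the $u_i$, with the following property. If $\beta_1,\dots,\beta_n$ lie in a number field of degree at most $D$, have height at most $B$ with $B\ge1$, and satisfy $\sum\beta_iu_i\ne0$, then
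\[
\log\Big|\sum\beta_iu_i\Big|\ge-C_1(DB)^{\kappa_n}.
\]
\end{theor}

Theorem \ref{main} will follow from Theorem \ref{isog} and the next statement.

\begin{theor}\label{main1}
There is an absolute constant $\kappa'\ge1$ such that, if $(j_1,j_2)$ is of Manin--Drinfeld type, every $s\in S(\oQ)$ with $\Phi_N(j_1(s),j_2(s))=0$ satisfies
\[
h(s)\ll\big(d(s)\log3N\big)^{\kappa'}.
\]
\end{theor}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{main1}: reduction to a cusp}

Suppose first that $\deg D_1\ne\deg D_2$. The quasi-equivalence of heights on a curve gives $h(s)\ll1+|h(j_1(s))-h(j_2(s))|$, and Lemma \ref{small}(a) concludes.

We may thus assume that $k(D_1-D_2)$ is the divisor of a function $u$, and we define $\mu$ as in Lemma \ref{small}(b). Both $j_1$ and $j_2$ are now non-constant. Fix a pole $P$ of $j_1$, which we may suppose rational over $K$. Fix a uniformizer $X\in K(\oS)$ at $P$ and a non-constant function $z\in K(\oS)$ whose only pole is $P$. Put $x=X(s)$.

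Choose radii $0<r_v\le1$, equal to $1$ for almost all $v$, such that $X$ identifies a neighbourhood $U_v$ of $P$ in $\oS(\CC_v)$ with the disc $|X|<r_v$. For almost all $v$ we take for $U_v$ the residue disc of $P$ in a smooth model. We say that $(v,\sigma)$ is \emph{close} if $s\in U_v$; then $x\ne0$. We are free to shrink finitely many of the $r_v$, independently of $s$.

Outside $U_v$ we have $\log^+|z|=O_v(1)$, and on $U_v$ we have $\log^+|z|\le(\deg z)\log|X|^{-1}+O_v(1)$. Therefore
\begin{equation}\label{prox}
h(s)\ll1+h(z(s))\ll1+\int_{\rm close}\log|x|^{-1}.
\end{equation}

The Tate parameter is a power series in $1/j$ with integer coefficients. So if $j_i$ has a pole of order $m_i$ at $P$, we obtain a series $q_i(X)\in K[[X]]$ of order $m_i$. For almost all $v$ this series and the Laurent series of $j_1,j_2,u$ have integral coefficients, and their leading coefficients are units. After shrinking finitely many $r_v$, we have $q_i=q_i(x)$ at every close $(v,\sigma)$, and $|j_i(s)|>1$. In particular \eqref{psi} applies there:
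\begin{equation}\label{key}
w^{12k}\,\Delta(q_2)^k\,\mu=\Delta(q_1(x))^k/u(s).
\end{equation}

We bound the integral in \eqref{prox} in two cases. We call an algebraic number \emph{small} if its degree is $\ll d$ and its height is $\ll\log3N$. Thus $\mu$ is small. Let $\kappa'=\max(\kappa_3,8)$, with $\kappa_3$ as in Theorem \ref{forms}.

\subsection{Proof of Theorem \ref{main1} when $j_2$ is regular at $P$}

Let $v$ be finite with $|j_2(P)|\le1$. We may assume $|j_2|\le1<|j_1|$ on $U_v$. Then $U_v$ contains no isogeny point, since potentially good reduction is invariant under isogeny. Only finitely many places remain, so it suffices to prove
\begin{equation}\label{goal}
\log|x|^{-1}\ll(d\log3N)^{\kappa'}
\end{equation}
for a fixed $v$ and every close $(v,\sigma)$.

The function $u$ has order $km_1$ at $P$. So the right side of \eqref{key} is $A(1+O(|x|))$ for a fixed $A\in K^\times$. Fix a Weierstrass curve $E$ over $K$ with invariant $j_2(P)$, coefficients $g_2,g_3$ and discriminant $\delta=g_2^3-27g_3^2$. We define a period $\theta$ such that
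\begin{equation}\label{theta}
w^{12}\Delta(q_2)=\delta\,\theta^{12}\big(1+O(|x|^{1/3})\big).
\end{equation}

Suppose $v$ is archimedean. The function $j$ is proper on $\cF$ and has ramification at most $3$. Hence $\tau_2=\tau_0+O(|x|^{1/3})$ for one of the finitely many $\tau_0\in\cF$ with $j(\tau_0)=j_2(P)$. Let $\omega_1,\omega_2$ be a basis of periods of $E$ with $\omega_1/\omega_2=\tau_0$, so that $\Delta(\exp(2\pi i\tau_0))=\delta(\omega_2/2\pi i)^{12}$. Since $|c|\le2|w|$, we have $c\tau_0+e=w(1+O(|x|^{1/3}))$. So \eqref{theta} holds with
\[
\theta=(c\omega_1+e\omega_2)/2\pi i .
\]

Suppose $v$ is finite and $|j_2(P)|>1$. Let $q$ be the Tate parameter of $E$, and let $Q,R$ be the normalized Eisenstein series of weights $4$ and $6$. As $E$ is isomorphic to the Tate curve over $\CC_v$, there is $\vartheta\in\CC_v^\times$ with
\begin{equation}\label{tate}
g_2=\vartheta^4Q(q)/12,\qquad g_3=-\vartheta^6R(q)/216 .
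\end{equation}
Then $\delta=\vartheta^{12}\Delta(q)$. Since $q_2=q+O(|x|)$, formula \eqref{theta} holds with $\theta=w/\vartheta$.

In both cases \eqref{key} and \eqref{theta} give $\theta^{12k}=A\delta^{-k}\mu^{-1}(1+O(|x|^{1/3}))$. Consequently some $12k$-th root $\beta$ of $A\delta^{-k}\mu^{-1}$ satisfies
\[
|\theta/\beta-1|\ll|x|^{1/(36k)}.
\]
The number $\beta$ is small, and in particular $\log|\beta|\ll d\log3N$.

If $v$ is archimedean we obtain
\[
|c\omega_1+e\omega_2-2\pi i\beta|\ll|\beta|\,|x|^{1/(36k)}.
\]
The left side is not zero, because the quotient of a non-zero period of $E$ by $\pi$ is transcendental \cite{Sch}. Theorem \ref{forms}, applied to $(\omega_1,\omega_2,2\pi i)$, gives \eqref{goal}.

If $v$ is finite we obtain $|\vartheta-w/\beta|\ll|x|^{1/(36k)}$. The number $w/\beta$ is small because $w$ divides $N$. So \eqref{goal} follows from Proposition \ref{padic} below. \qed

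\medskip
The transcendence of $\vartheta$ is a theorem of Bertrand \cite{Be}. We prove the measure we need by Gelfond's method.

\begin{prop}\label{padic}
Let $q\in\CC_p$ with $0<|q|<1$, and let $\vartheta\in\CC_p^\times$ be such that the numbers $g_2,g_3$ in \eqref{tate} are algebraic. There is an effective constant $C_2$ such that
\[
\log|\vartheta-\beta|\ge-C_2(DB)^8
\]
for every algebraic $\beta\in\CC_p^\times$ of degree at most $D$ and height at most $B$, where $B\ge1$.
\end{prop}

\begin{proof}
Here implied constants depend only on $p,q,\vartheta$. Let $L=\lceil C_3(DB)^2\rceil$ with $C_3$ large. We suppose that $|\vartheta-\beta|\le\exp(-L^4)$ and derive a contradiction.

Consider the Tate function and the theta function
\begin{gather*}
\wp_q(T)=\frac1{12}+\sum_{n\in\ZZ}\frac{q^nT}{(1-q^nT)^2}-2\sum_{n\ge1}\frac{q^n}{(1-q^n)^2},\\
\Theta(T)=(1-T)\prod_{n\ge1}(1-q^nT)(1-q^n/T).
\end{gather*}
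The series $y(t)=\vartheta^2\wp_q(-\exp(\vartheta t))$ satisfies $y''=6y^2-g_2/2$ and $y'(0)=0$, and $y_0=y(0)$ is a root of $4y^3-g_2y-g_3$. So $y$ has algebraic coefficients: it is the expansion at a half-period of the Weierstrass function with invariants $g_2,g_3$.

\smallskip
\emph{Construction.} For $\xi\in\{\beta,\vartheta\}$ put
\[
G_\xi(t)=\sum_{l=0}^{L-1}\sum_{m=0}^{7}p_{lm}\,(-\exp(\xi t))^l\,y(t)^m .
\]
For $i\le2L^2$, the derivative $G_\xi^{(i)}(0)$ is a linear form in the $p_{lm}$. Its coefficients are polynomials over $\ZZ$ in $\xi,y_0,g_2/2$, of degree $O(i+1)$ and logarithmic length $O((i+1)\log L)$.

We impose the $4L$ equations $G_\beta^{(i)}(0)=0$, $i<4L$, on the $8L$ unknowns $p_{lm}$, taken in the field $\QQ(\beta,y_0,g_2)$. The logarithm of the root discriminant of this field is $O(DB)$. Siegel's lemma \cite{BV} thus gives a non-zero solution of height $O(L(B+\log L))$. We divide it by a coordinate of largest $p$-adic absolute value.

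\smallskip
\emph{Order of vanishing.} Let $n\ge4L$ be the order of $G_\beta$ at $0$. Embed the coefficients in $\CC$. Then $G_\beta=\sum_l f_l(t)\exp(l\beta t)$, where the $f_l$ are elliptic functions with poles of order at most $14$ at one common point modulo periods.

The $r\le L$ non-zero terms of this sum transform under the periods by distinct characters, because $\beta\ne0$. So they are linearly independent. Their Wronskian is an exponential times a non-zero elliptic function with at most $14r+r^2$ poles, and it vanishes at $0$ to order at least $n-r$. Hence $n\le L^2+15L\le2L^2$.

The non-zero number $\alpha=G_\beta^{(n)}(0)$ has degree $O(D)$ and height $O(n(B+\log L))$. Liouville's inequality gives
\begin{equation}\label{lower}
\log|\alpha|\ge-O\big(Dn(B+\log L)\big).
\end{equation}

\smallskip
\emph{Upper bound.} The function
\[
G(T)=\Theta(T)^{14}\sum_{l,m}p_{lm}T^l\big(\vartheta^2\wp_q(T)\big)^m=\sum_{\nu\in\ZZ}a_\nu T^\nu
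\]
is holomorphic on $\CC_p^\times$. We have $\Theta(qT)=-T^{-1}\Theta(T)$ and $\wp_q(qT)=\wp_q(T)$. It follows that, for $\rho\ge1$, on the two circles $\log|T|=\pm\rho$ we have $\log|G|\le L\rho+O(\rho^2)$. Thus $\log|a_\nu|\le(L-|\nu|)\rho+O(\rho^2)$. Take $\rho=\epsilon L$ with $\epsilon>0$ a small constant. As $n\ge4L$, we get
\[
\log|a_\nu|\le-\epsilon nL/8\qquad\text{for }|\nu|\ge n/2 .
\]

Let $b_i$ be the Taylor coefficients of $G$ at $T=-1$, and put $n'=\lfloor n/2\rfloor$. We compute the $n$-th Taylor coefficient of $T^{n'}G$ at $-1$ in two ways. It is $\pm b_n$ plus an integral combination of $b_0,\dots,b_{n-1}$. It is also $\sum_\nu\pm\binom{\nu+n'}{n}a_\nu$, and the binomial coefficient vanishes unless $|\nu|\ge n/2$. Hence
\[
|b_n|\le\max\big(|b_0|,\dots,|b_{n-1}|,\exp(-\epsilon nL/8)\big).
\]

The vectors $(b_i)_{i\le n}$ and $(G_\vartheta^{(i)}(0))_{i\le n}$ are related by a triangular matrix. Its entries and those of its inverse have size at most $\exp(O(n))$. Indeed $T=-\exp(\vartheta t)$ is a local analytic change of variable, $\Theta(-1)\ne0$, and $|i!|\ge p^{-i}$. Moreover
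\[
|G_\vartheta^{(i)}(0)-G_\beta^{(i)}(0)|\le\exp(O(n)-L^4)\qquad(i\le n).
\]
So $|b_i|\le\exp(O(n)-L^4)$ for $i<n$. Since $L^4\ge nL$, we conclude that $\log|\alpha|\le O(n)-\epsilon nL/8$.

Comparing with \eqref{lower} gives $L\ll D(B+\log L)$, which is false if $C_3$ is large enough.
\end{proof}

\subsection{Proof of Theorem \ref{main1} when $j_2$ has a pole at $P$}

Now $u$ has order $k(m_1-m_2)$ at $P$, so the series
\[
F(X)=\big(\Delta(q_1(X))/\Delta(q_2(X))\big)^k\big/u
\]
lies in $K[[X]]$ and $F(0)\ne0$. At every close $(v,\sigma)$, equation \eqref{key} reads
\begin{equation}\label{keyB}
w^{12k}\mu=F(x).
\end{equation}

By Lemma \ref{nonconst} below, $F$ is not constant. For almost all $v$ it has integral coefficients and the leading coefficient of $F-F(0)$ is a unit. After shrinking finitely many $r_v$, we therefore have at every close $(v,\sigma)$
\begin{equation}\label{liou}
w^{12k}\mu\ne F(0),\qquad\log|x|^{-1}\le\log\big|w^{12k}\mu-F(0)\big|^{-1}+O_v(1).
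\end{equation}

For all $v$ outside a fixed finite set, $|q_i(x)|=|x|^{m_i}$. The relation $q_1^w=q_2^{N/w}$ then forces $w^2m_1=Nm_2$. So $w^{12k}\mu-F(0)$ is the same non-zero small number at all the close $(v,\sigma)$ with $v$ outside this set. By \eqref{liou} their total contribution to \eqref{prox} is $\ll\log3N$.

It remains to prove \eqref{goal} for a fixed $v$. Suppose that $v$ is finite, or that $v$ is archimedean and $c=0$. Then $w$ is an integer dividing $N$, so $w^{12k}\mu-F(0)$ is small. Liouville's inequality and \eqref{liou} give $\log|x|^{-1}\ll d\log3N$.

\medskip
Suppose finally that $v$ is archimedean and $c\ne0$. Define $f\in1+XK[[X]]$, $g\in XK[[X]]$ and $\alpha\in K^\times$ by
\[
f^{12k}=F/F(0),\qquad q_1(X)^{m_2}/q_2(X)^{m_1}=\alpha\exp g(X).
\]
We may assume that $f$, $1/f$ and $g$ are holomorphic and bounded on $|X|<2r_v$. Let $\nu\ge1$ be the order of $f-1$, which is finite because $F$ is not constant.

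By \eqref{keyB}, the number $\beta=w/f(x)$ satisfies $\beta^{12k}=F(0)/\mu$. So it is algebraic and small, and $1\ll|\beta|\ll N$. Equations \eqref{matrix} become
\[
c\tau_2=\beta f(x)-e,\qquad c\tau_1=a-N\beta^{-1}f(x)^{-1}.
\]
On the other hand $2\pi i(m_2\tau_1-m_1\tau_2)=\ell+g(x)$ for a logarithm $\ell$ of $\alpha$. The real parts of $\tau_1$ and $\tau_2$ are bounded, so $\ell$ lies in a fixed finite set. Eliminating $\tau_1$ and $\tau_2$, we find that $x$ is a zero of
\[
H(X)=c\big(\ell+g(X)\big)-2\pi i(m_2a+m_1e)+2\pi i\,W(X),
\]
where $W=m_1\beta f+m_2N\beta^{-1}f^{-1}$. We have $|H|\ll N$ on $|X|<2r_v$. The series
\[
W-W(0)=(f-1)\big(m_1\beta-m_2N\beta^{-1}f^{-1}\big)
\]
has order $\nu$ or $2\nu$. The coefficients of $g$ and $W$ are algebraic and $\pi$ is transcendental. Hence $H$ has order at most $2\nu$ at $X=0$.

Let $\Lambda$ be the first non-zero coefficient of $H$. Since $H(x)=0$ and $x\ne0$, Cauchy's inequalities give $|\Lambda|\ll N|x|$. But $\Lambda$ is a linear form in $1,\ell,2\pi i$ with small coefficients. Theorem \ref{forms} now gives \eqref{goal}, and the proof of Theorem \ref{main1} is complete. \qed

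\begin{lem}\label{nonconst}
The series $F$ is not constant.
\end{lem}

\begin{proof}
Remove from $S(\CC)$ the points where $j_1$ or $j_2$ equals $0$ or $1728$. The branches of $\tau_1,\tau_2$ near $P$ extend to holomorphic functions on the universal cover of what remains. Their monodromy representations $\rho_1,\rho_2$ have images of finite index in $\mathrm{PSL}_2(\ZZ)$.

If $F$ is constant, then $(\Delta(q_1)/\Delta(q_2))^k=F(0)u$ is single-valued. Choose a loop whose image under $\rho_i$ has lower row $(c_i,e_i)$, with $c_1\ne0$. The modularity of $\Delta$ gives $(c_1\tau_1+e_1)^{12k}=(c_2\tau_2+e_2)^{12k}$. Hence $\tau_1=\gamma\tau_2$ for a constant $\gamma\in\mathrm{PGL}_2(\CC)$, and so $\rho_1=\gamma\rho_2\gamma^{-1}$.

Every point of $\PP^1(\QQ)$ is fixed by a parabolic element in the image of $\rho_2$. Thus $\gamma$ maps $\PP^1(\QQ)$ into itself, and it lies in $\mathrm{PGL}_2(\QQ)$. Its determinant is positive, as $\tau_1$ and $\tau_2$ are in the upper half plane. Then $j_1$ and $j_2$ satisfy a modular relation, contrary to the assumption of \S\ref{setting}.
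\end{proof}

\subsection{Proof of Theorem \ref{main} and of Corollary \ref{cor1}}

Let $N=N(s)$ and $d=d(s)$. Theorems \ref{isog} and \ref{main1} give
\[
N\ll d^2\big(1+h(s)+\log d\big)^2\ll d^{2\kappa'+2}(\log3N)^{2\kappa'}\ll d^{2\kappa'+2}N^{1/2}.
\]
So $N\ll d^{4\kappa'+4}$. Theorem \ref{main1} then gives $h(s)\ll d^{2\kappa'}$. This proves Theorem \ref{main}.

In genus zero every divisor of degree zero is principal over $\oQ$, so the theorem applies to every pair. The isogeny points of degree at most $d$ are among the zeros of the finitely many non-zero functions $\Phi_N(j_1,j_2)$ with $N\le Cd^\kappa$. This proves Corollary \ref{cor1}. \qed

\subsection{Proof of Corollary \ref{cor2}}

It suffices to prove (b). We follow the counting argument of Habegger and Pila \cite{HP12}, \cite{HP16}. The constants in this subsection need not be effective.

Let $K$ be a number field over which $Y$ is defined. Let $j_1,\dots,j_n$ be its coordinates, and let $r$ be the number of non-constant ones. Since $Y$ is Hodge generic, its constant coordinates are not singular moduli and are pairwise non-isogenous. Consider conditions of two kinds on a point $s\in Y$:
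\begin{itemize}
\item[$(a,a)$:] $j_a(s)$ is a singular modulus;
\item[$(a,b)$:] $j_a(s)$ and $j_b(s)$ are invariants of isogenous curves, where $a<b$.
\end{itemize}
A point on a special subvariety of codimension at least $2$ satisfies two distinct conditions. We fix two of them, $(a,b)$ and $(a',b')$, and show that finitely many smooth points $s$ of $Y$ satisfy both. Such points are algebraic, and each of the two conditions involves a non-constant coordinate. Put $d=[K(s):\QQ]$.

\smallskip
\emph{Bounds for the complexity.} If $j_a(s)$ is a singular modulus of discriminant $\mathfrak d$, Siegel's lower bound for class numbers gives $|\mathfrak d|\ll d^3$. Moreover $h(j_a(s))\ll|\mathfrak d|^{1/2}$. If neither condition is of the first kind, one of them concerns a pair of Manin--Drinfeld type, and Theorem \ref{main} applies to that pair. (A pair with exactly one constant coordinate is of this type.)

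In all cases some non-constant coordinate of $s$ has height bounded by a polynomial in $d$, and hence so do all coordinates. By Theorem \ref{isog}, the isogenies occurring in the two conditions can be chosen of degree bounded by a polynomial in $d$.

The conjugates of $s$ over $K$ satisfy the same conditions, with the same degrees and discriminants. Lift each of them to a point $\tau\in\cF^n$. Then
\begin{equation}\label{relations}
\tau_a=\gamma\tau_b,\qquad\tau_{a'}=\gamma'\tau_{b'}
\end{equation}
for integral matrices $\gamma,\gamma'$ of positive determinant, which are non-scalar for a condition of the first kind. Their entries are bounded by a polynomial in $d$. For an isogeny this follows from the bounds after \eqref{matrix}. If $\tau_a$ is a root of the reduced form $AT^2+BT+C$, take $\gamma=\big(\begin{smallmatrix}-B&-C\\A&0\end{smallmatrix}\big)$.

\smallskip
\emph{Counting.} Let $Z\subset M_2(\RR)^2\times\cF^n$ be the set of triples $(\gamma,\gamma',\tau)$ satisfying $j(\tau)\in Y$ and \eqref{relations}, with the same requirements of positive determinant and of being non-scalar. It is definable in $\RR_{\rm an,exp}$ \cite{PS}.

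We apply the following form of the Pila--Wilkie theorem \cite[Cor.~7.2]{HP16}. For every $\epsilon>0$ there is $C_\epsilon$ with this property. Suppose that more than $C_\epsilon T^\epsilon$ values of $\tau$ occur in points of $Z$ whose matrices are rational of multiplicative height at most $T$. Then $Z$ contains a real analytic arc $t\mapsto(\gamma(t),\gamma'(t),\tau(t))$ along which $(\gamma,\gamma')$ is semi-algebraic and $\tau$ is not constant.

The conjugates of $s$ provide $d/[K:\QQ]$ values of $\tau$, with $T$ polynomial in $d$. So such an arc exists if $d$ is large enough.

\smallskip
\emph{Functional transcendence.} The entries of $\gamma(t),\gamma'(t)$ generate a field $M$ of transcendence degree at most $1$ over $\CC$. Form a graph whose vertices are the $r$ non-constant coordinates and one more vertex $*$. An isogeny condition between two non-constant coordinates is an edge joining them. Any other condition is an edge joining its non-constant coordinate to $*$.

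Our two conditions give distinct edges. Otherwise, at $s$, a constant coordinate would be isogenous to another one or to a singular modulus. So the graph has $r-2$ components not containing $*$. By \eqref{relations}, each of them contributes at most $1$ to the transcendence degree of $M(\tau(t))$ over $M$, and the component of $*$ contributes $0$. As $j(\tau(t))$ lies on a curve,
\[
\operatorname{tr.deg}_\CC\CC\big(\tau(t),j(\tau(t))\big)\le(r-2)+1+1=r .
\]

The arc $j(\tau(t))$ is Zariski dense in $Y$. So $r$ of the functions $\tau_i(t)$ are non-constant, and no two of these are related by an element of $\mathrm{GL}_2^+(\QQ)$. For such functions the Ax--Schanuel theorem for $j$ \cite{PT} says that the transcendence degree above is at least $r+1$. This is a contradiction.

Hence $d$ is bounded, and so are the degrees of the isogenies and the discriminants. This leaves finitely many points $s$. \qed

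\begin{rem}
We have not proved Conjecture \ref{LGO} when $D_1-D_2$ has degree zero and infinite order. The multiplier is then a point of a non-trivial $\GG_m$-torsor, and its coordinate in a trivialization has height comparable to $h(s)$. This is too large for Theorem \ref{forms} to be of use. By the argument above, that case is all that separates Corollary \ref{cor2} from Conjecture \ref{ZP} for all curves over $\oQ$.
\end{rem}

\begin{thebibliography}{BMZ13}

\bibitem[An98]{An} Y. Andr\'e, {\it Finitude des couples d'invariants modulaires singuliers sur une courbe alg\'ebrique plane non modulaire}, J. Reine Angew. Math. {\bf 505} (1998), 203--208.

\bibitem[BKU24]{BKU} G. Baldi, B. Klingler, E. Ullmo, {\it On the distribution of the Hodge locus}, Invent. Math. {\bf 235} (2024), 441--487.

\bibitem[Be76]{Be} D. Bertrand, {\it S\'eries d'Eisenstein et transcendance}, Bull. Soc. Math. France {\bf 104} (1976), 309--321.

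\bibitem[BMZ13]{BMZ} Yu. Bilu, D. Masser, U. Zannier, {\it An effective ``theorem of Andr\'e'' for CM-points on a plane curve}, Math. Proc. Cambridge Philos. Soc. {\bf 154} (2013), 145--152.

\bibitem[BV83]{BV} E. Bombieri, J. Vaaler, {\it On Siegel's lemma}, Invent. Math. {\bf 73} (1983), 11--32.

\bibitem[CT13]{CT} A. Cadoret, A. Tamagawa, {\it A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. {\bf 162} (2013), 2301--2344.

\bibitem[CDK95]{CDK} E. Cattani, P. Deligne, A. Kaplan, {\it On the locus of Hodge classes}, J. Amer. Math. Soc. {\bf 8} (1995), 483--506.

\bibitem[DO25]{DO} C. Daw, M. Orr, {\it Zilber--Pink in a product of modular curves assuming multiplicative degeneration}, Duke Math. J. {\bf 174} (2025).

\bibitem[GR14]{GR} \'E. Gaudron, G. R\'emond, {\it Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. {\bf 89} (2014), 343--403.

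\bibitem[Ha10]{Hab} P. Habegger, {\it Weakly bounded height on modular curves}, Acta Math. Vietnam. {\bf 35} (2010), 43--69.

\bibitem[HP12]{HP12} P. Habegger, J. Pila, {\it Some unlikely intersections beyond Andr\'e--Oort}, Compos. Math. {\bf 148} (2012), 1--27.

\bibitem[HP16]{HP16} P. Habegger, J. Pila, {\it O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 49} (2016), 813--858.

\bibitem[HK91]{HK} N. Hirata-Kohno, {\it Formes lin\'eaires de logarithmes de points alg\'ebriques sur les groupes alg\'ebriques}, Invent. Math. {\bf 104} (1991), 401--433.

\bibitem[KOU23]{KOU} B. Klingler, A. Otwinowska, D. Urbanik, {\it On the fields of definition of Hodge loci}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 56} (2023).

\bibitem[K\"u12]{Ku} L. K\"uhne, {\it An effective result of Andr\'e--Oort type}, Ann. of Math. {\bf 176} (2012), 651--671.

\bibitem[MW90]{MW} D. Masser, G. W\"ustholz, {\it Estimating isogenies on elliptic curves}, Invent. Math. {\bf 100} (1990), 1--24.

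\bibitem[OAI26]{OAI} OpenAI, {\it Elliptic squares and Zilber--Pink for curves in $\mathcal A_2$}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem[Pa26]{Pap} G. Papas, {\it The Zilber--Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.

\bibitem[PS04]{PS} Y. Peterzil, S. Starchenko, {\it Uniform definability of the Weierstrass $\wp$ functions and generalized tori of dimension one}, Selecta Math. {\bf 10} (2004), 525--550.

\bibitem[PW88]{PW} P. Philippon, M. Waldschmidt, {\it Formes lin\'eaires de logarithmes sur les groupes alg\'ebriques commutatifs}, Illinois J. Math. {\bf 32} (1988), 281--314.

\bibitem[PT16]{PT} J. Pila, J. Tsimerman, {\it Ax--Schanuel for the $j$-function}, Duke Math. J. {\bf 165} (2016), 2587--2605.

\bibitem[Sc37]{Sch} Th. Schneider, {\it Arithmetische Untersuchungen elliptischer Integrale}, Math. Ann. {\bf 113} (1937), 1--13.

\end{thebibliography}
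\end{document}
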